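\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand\R{{\mathbf{R}}}
\newcommand\Z{{\mathbf{Z}}}
\newcommand\F{{\mathbf{F}}}
\newcommand\T{{\mathbf{T}}}
\newcommand\E{{\mathbf{E}}}
\renewcommand\P{{\mathbf{P}}}
\newcommand\Bc{{\mathbf c}}
\newcommand\Br{{\mathbf r}}
\newcommand\Bx{{\mathbf x}}
\newcommand\one{{\mathbf 1}}
\newcommand\CS{{\mathcal S}}
\newcommand\CL{{\mathcal L}}
\newcommand\CZ{{\mathcal Z}}
\newcommand\CR{{\mathcal R}}
\newcommand\vol{\operatorname{vol}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{claim}[subsection]{Claim}

\begin{document}

\title[Sharp singularity asymptotics for equal row-sums]{Sharp asymptotics for the singularity of random combinatorial matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

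\begin{abstract}
Choose the rows of an $n$ by $n$ matrix independently and uniformly among the $(0,1)$ vectors with $d$ ones. For $d=n/2$ we prove that the singularity probability is $(\sqrt{\pi/8}+o(1))n^{5/2}2^{-n}$. More precisely, we find its part of exponential order $2^{-n}$ exactly, together with the asymptotics of the remainder, which has order $n^{9/2}(3/8)^n$. For all $1\le d\le n/2$, the singularity probability is asymptotic to the probability of a zero column or two equal rows. The proofs combine a $3$-adic Littlewood-Offord estimate with a bound on the torsion of the cokernel.
\end{abstract}

\maketitle

\section{Introduction}

Let $A_n$ be an $n$ by $n$ matrix of independent uniform signs. Koml\'os \cite{K} proved that the probability that such a matrix is singular tends to zero. Kahn, Koml\'os and Szemer\'edi \cite{KKSz} gave an exponential bound, which was improved in \cite{TV,BVW}, and Tikhomirov \cite{T} found the correct rate $(1/2+o(1))^n$. Recently Hu, Song and Wu \cite{HSW} obtained
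$$\P(A_n \mbox{ is singular})=2n(n-1)2^{-n}+O_\epsilon(n^{1+\epsilon}2^{-n}).$$
The true remainder is expected to come from relations among four rows or columns, and to have size $(3/8+o(1))^n$; see \cite{AD}. As far as we know, no bound on it below $2^{-n}$ has been proved. For sparse or biased independent entries, sharp results can be found in \cite{BR,LT,JSS2}.

This paper concerns a model with dependent entries. Let $Q_{n,d}$ be the $n$ by $n$ matrix whose rows are independent and uniform among the $(0,1)$ vectors with exactly $d$ ones. For even $n$, put $Q_n=Q_{n,n/2}$. Nguyen \cite{Ng} showed that $Q_n$ is singular with probability $O(n^{-C})$ for every $C$, and conjectured that
$$\P(Q_n \mbox{ is singular})=(1/2+o(1))^n.$$
Ferber, Jain, Luh and Samotij \cite{FJLS} reached $\exp(-n^c)$, and Tran \cite{Tr} reached $\exp(-cn)$. The conjecture was then proved by Jain, Sah and Sawhney \cite[Theorem 1.4]{JSS1}. Theirs is the best earlier bound known to us, and it leaves a factor $e^{o(n)}$ undetermined.

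The matrix $Q_n$ is singular if it has two equal rows, two complementary or equal columns, or a constant column. (For the column events, note that the columns add up to a constant vector.) The probabilities of these \emph{elementary events} have sum
$$E_n:=\binom n2\binom{n}{n/2}^{-1}+\binom n2\frac{n^n+(n-2)^n}{(2n-2)^n}+\frac{2n}{2^n}.$$
We show that $E_n$ is correct up to an exponentially small relative error, and we determine that error.

\begin{theorem}[Main result]\label{theorem:main}
For even $n$,
$$\P(Q_n \mbox{ is singular})=E_n+\frac{3\sqrt{6\pi}}{64}\,n^{9/2}\Big(\frac38\Big)^n+O\Big(n^4\Big(\frac38\Big)^n\Big).$$
In particular, $\P(Q_n \mbox{ is singular})=(\sqrt{\pi/8}+o(1))\,n^{5/2}2^{-n}$.
\end{theorem}

The second term comes from two pairs of rows with the same sum. Our method does not reach the next expected exponential order, $(5/16)^n$.

For general $d$, Ferber, Kwan and Sauermann \cite{FKS} proved a conjecture of Aigner-Horev and Person \cite{AP}: the singularity probability is $o(1)$ when $\min(d,n-d)\ge(1+\epsilon)\log n$. Li, Litvak and Yu \cite[Conjecture 8.2]{LLY} formulated a finer conjecture in terms of zero columns, equal rows and equal columns. Our second result gives the leading order for every $d$.

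\begin{theorem}[All row-sums]\label{theorem:all}
Uniformly in $1\le d\le n/2$,
$$\P(Q_{n,d} \mbox{ is singular})=(1+o(1))\,\P(Q_{n,d}\mbox{ has a zero column or two equal rows}).$$
If $d-\log n\to\infty$, this equals
$$(1+o(1))\bigg(n\Big(1-\frac dn\Big)^n+\binom n2\binom nd^{-1}\bigg).$$
\end{theorem}

The two terms are comparable when $d=n/2-\frac34\log n+O(1)$. The coefficients of a relation among the rows add up to zero, so the range $n/2<d<n$ follows by exchanging zeros and ones.

Section \ref{section:tools} states our three tools, and Section \ref{section:lemmas} collects elementary estimates. The two theorems are deduced in Section \ref{section:proof}. The tools are proved in the last three sections.

{\bf Notation.} Throughout, $n$ is large, $p=d/n\le1/2$, and $Q=Q_{n,d}$ has rows $\Br_1,\dots,\Br_n$. The first $n-1$ rows form the matrix $Q'$, and $\Bx$ is an independent copy of a row. The all-ones vector is $\one$. Let $\CZ$ be the event that $Q$ has a zero column, and $\CR$ the event that it has two equal rows. Put
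$$\mu=n(1-p)^n,\qquad \nu=\binom n2\binom nd^{-1},\qquad \beta=p^2+(1-p)^2.$$

We write $\T=\R/\Z$ and $e(\theta)=e^{2\pi i\theta}$. For $\xi\in\T^N$, $\|\xi\|$ is the Euclidean distance from $\xi$ to $0$, and $\vol$ is the Haar probability measure. For an integer matrix $A$ with $N$ rows,
$$K(A):=\{\xi\in\T^N:\xi^TA=0\}.$$
Implied constants are absolute, and $\omega(n)/n\to\infty$ uniformly in $d$.

\section{The main tools}\label{section:tools}

The matrix $Q'$ has a nonzero rational kernel vector, which cannot be constant. Subtracting a constant from it and rescaling, we obtain a primitive vector $v\in\Z^n$ and an integer $b$ with
$$v_1=0,\qquad Q'v=b\one.$$
We fix such a pair as a function of $Q'$. Note that $v$ is non-constant modulo every prime. If $\Br_n$ is a linear combination of the other rows, then the coefficients add up to one, and so $v\cdot\Br_n=b$.

The argument has two steps.

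\begin{itemize}
\item (Concentration Step) Unless $v$ is almost constant modulo $3$, the probability $\P_\Bx(v\cdot\Bx=b)$ is very small. For dense rows it is not much larger than $\binom nd^{-1}$.
\vskip .1in
\item (Torsion Step) That bound cannot be substantially improved, because $\Bx$ may repeat an earlier row. However, a long relation among the rows must have a large coefficient, say at $\Br_n$. This produces an element of large order in $K(Q')$, which is an exponentially rare event depending on $Q'$ alone. The two gains therefore multiply.
\end{itemize}

Let $\gamma>0$ be a small absolute constant, fixed in Lemma \ref{lemma:columns}. We call $v$ \emph{spread} if no residue class modulo $3$ contains more than $(1-\gamma)n$ of its coordinates. Put
$$R=e^{2d}\ \mbox{ if } p<1/100,\qquad R=\binom nd^{0.995}\ \mbox{ if } p\ge1/100.$$

\begin{theorem}[Concentration Step]\label{theorem:conc}
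Assume that $d\ge\frac12\log n$. With probability $1-e^{-\omega(n)}$, either $v$ is not spread or
$$\P_\Bx(v\cdot\Bx=b)=O(1/R).$$
\end{theorem}

The proof follows the plan of Tikhomirov's inversion of randomness \cite{T}: find a threshold scale, and show that very few vectors are concentrated at that scale. Our scales are powers of $3$, so no rounding is needed. We count with a high moment of the high-frequency part of a Fourier expansion, a device used over the reals in \cite{HSW}.

For the Torsion Step we need anti-concentration to all moduli at once. Call a subgroup of $\T^N$ \emph{admissible} if it is cyclic of order at most $n^n$, and each of its nonzero elements has more than $n^{0.9}$ nonzero coordinates. A \emph{face} of $\{0,1\}^N$ is a subset obtained by fixing some coordinates.

\begin{theorem}[Subgroups of the kernel]\label{theorem:torus}
Assume that $p\ge0.45$. Let $A$ be $Q$ or $Q'$, and let $N$ be its number of rows. With probability $1-e^{-\omega(n)}$, every admissible $\Gamma\subset K(A)$ has the following properties, where $q_*=\min(|\Gamma|,1.4^n)$.
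\begin{itemize}
\item[(i)] The proportion of $\xi\in\Gamma$ with $\|\xi\|\le3\log n$ is at most $1/q_*$.
\item[(ii)] In every face of $\{0,1\}^N$ of dimension at least $0.49n$, the proportion of points orthogonal to $\Gamma$ is at most $2e^{\sqrt n}/q_*$.
\end{itemize}
\end{theorem}

Here we use the sumset argument of Hal\'asz \cite{H}, Riesz products, and a sampling of frequencies in the spirit of Campos, Mattos, Morris and Morrison \cite{CMMM}.

\begin{theorem}[Torsion Step]\label{theorem:torsion}
Assume that $p\ge0.45$. The probability that $Q'$ has rank $n-1$ and $K(Q')$ has an element of order at least $1.39^n$ is $O(1.36^{-n})$.
\end{theorem}

The candidate orders will be divisors of a determinant that has already been exposed. This way of handling large primes is borrowed from the work of Nguyen and Paquette \cite{NP} and Nguyen and Wood \cite{NW} on random cokernels.

\section{Further supporting lemmas}\label{section:lemmas}

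\subsection{Standard estimates}
Stirling's formula gives
\begin{equation}\label{eqn:iid}
\binom ndp^d(1-p)^{n-d}\ge\frac1{3\sqrt d}.
\end{equation}
So an event determined by $m$ rows has probability at most $(3\sqrt d)^m$ times its probability in the \emph{iid model}, in which the entries are independent Bernoulli$(p)$ variables.

Over any field, a subspace of dimension at most $m$ projects injectively onto some $m$ coordinates. It therefore contains at most $2^m$ vectors with $(0,1)$ entries, and at most $\sum_{i\le d}\binom mi$ of these have $d$ ones. We call this \emph{Odlyzko's bound} \cite{O}.

We also use, for $h>0$,
\begin{equation}\label{eqn:char}
|1-p+pe(\theta)|^2=1-4p(1-p)\sin^2\pi\theta\le e^{-8p\|\theta\|^2},
\end{equation}
\begin{equation}\label{eqn:gauss}
\frac1q\sum_{t=0}^{q-1}e^{-h\|t/q\|^2}\le\frac1q+\sqrt{\frac\pi h}.
\end{equation}

\begin{lemma}[Erd\H{o}s-Littlewood-Offord inequality modulo $q$]\label{lemma:LO}
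Let $q\ge2$ and $w\in(\Z/q\Z)^n$. Assume that there are $s$ disjoint pairs $\{i,j\}$ for which $w_i-w_j$ is a unit. Then for every $a$,
$$\P(w\cdot\Bx=a)\le1/q+O\big((sp)^{-1/2}\big).$$
If $sp\ge1/4$, this probability is also at most $11/12$.
\end{lemma}

\begin{proof}(of Lemma \ref{lemma:LO})
Let $X$ count the pairs on which $\Bx$ takes two different values. One pair does so with probability $\alpha=\frac{2d(n-d)}{n(n-1)}\ge p$, and two given pairs do so with probability at most $(1+O(1/n))\alpha^2$. Hence
$$\E X\ge sp,\qquad \E X^2\le\E X+(1+O(1/n))(\E X)^2.$$
It follows that $\P(X<sp/2)=O(1/(sp))$, and that $\P(X\ge1)\ge1/6$ when $sp\ge1/4$.

Condition on everything except the orientations of these $X$ pairs, which are independent and uniform. If $X\ge1$, the conditional probability that $w\cdot\Bx=a$ is at most $1/2$. By Fourier inversion, H\"older's inequality and \eqref{eqn:gauss}, it is also at most $\frac1q\sum_t|\cos(\pi t/q)|^X\le1/q+O(X^{-1/2})$.
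\end{proof}

\subsection{Short relations}
As in \cite{FKS}, we detect short relations after reduction by a small modulus. Let $\CS_s$ be the event that $Qw$ is constant for some $w\in\F_3^n$ with exactly $s$ nonzero coordinates, and let $\CS=\bigcup_{1\le s\le\gamma n}\CS_s$. Observe that $\CS_1\cup\CS_2$ is the event that $Q$ has a constant column, or two equal or complementary columns.

\begin{lemma}[Relations among columns]\label{lemma:columns}
If $\gamma$ is small enough, the following hold.
\begin{itemize}
\item[(i)] If $p\ge1/100$, then $\P(\CS\setminus\CZ)=O(n^2\beta^n)$.
\item[(ii)] If $p=1/2$, then $\sum_{3\le s\le\gamma n}\P(\CS_s)=O(n^4(3/8)^n)$.
\item[(iii)] If $p<1/100$ and $d-\log n$ is bounded below, then $\P(\CS\setminus\CZ)=o(\mu)$.
\end{itemize}
\end{lemma}

\begin{proof}(of Lemma \ref{lemma:columns})
Let $\theta_s$ be the maximum of $\P(w\cdot\Bx=a)$ over $a\in\F_3$ and $w$ of support size $s$. Then
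$$\P(\CS_s)\le3\cdot2^s\binom ns\theta_s^n.$$
The prefactors have sum at most $e^{hn}$ over $s\le\gamma n$, where $h\to0$ as $\gamma\to0$. Lemma \ref{lemma:LO} applies to $w$, since we can pair its support with zero coordinates.

Suppose that $p\ge1/100$. Then there is a constant $s_0$ such that $\theta_s\le0.35$ for $s_0\le s\le\gamma n$. For $s<s_0$, the law of $s$ coordinates of $\Bx$ is within $O(1/n)$ of the iid law. Under the iid law, Fourier inversion bounds the probability of each value by
\begin{equation}\label{eqn:three}
\tfrac13+\tfrac23\chi^{s/2},\qquad\mbox{where }\chi=1-3p(1-p)\in[1/4,0.98].
\end{equation}
For $s=2$ this equals $\beta\ge1/2$. Thus $\theta_2\le\beta+O(1/n)$, and $\theta_s\le(1-c)\beta$ for $3\le s\le\gamma n$, with $c>0$ absolute. Also $\P(\CS_1\setminus\CZ)\le np^n$. This proves (i).

When $p=1/2$, the largest iid probability is $3/8$ for $s=3,4$. It is $11/32$ for $s=5$, and it does not increase with $s$. So $\theta_3,\theta_4\le3/8+O(1/n)$ and $\theta_s\le0.35$ for $5\le s\le\gamma n$, which gives (ii).

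For (iii), put $\lambda=ne^{-d}$, so that $\lambda e^{-dp}\le\mu\le\lambda$. For $s\ge1/(4p)$ we have $\theta_s\le11/12$, so these $s$ contribute at most $0.95^n=o(\mu)$.

Let $s\le1/(4p)$, and let $X$ count the ones of $\Bx$ in the support of $w$. Then $\P(X\ge1)\le sp$ and $\P(X=1)\ge\E X(2-X)\ge sp-s^2p^2$. Hence $\theta_s\le1-sp+s^2p^2$, and
$$\P(\CS_s)\le3(2e\,g(s))^s,\qquad g(s):=\lambda e^{sdp}/s.$$
The function $g$ is convex, and $g(1/(4p))=4de^{-3d/4}$. Passing to subsequences, we have two cases.

{\bf Case 1.} Assume that $\lambda\to0$. Then $\lambda e^{5dp}\to0$, as one sees by treating $d\le\sqrt n$ and $d>\sqrt n$ separately. The range $2\le s\le1/(4p)$ therefore contributes $O(g(2)^2+d^2e^{-3d/2})=o(\mu)$. Also $\P(\CS_1\setminus\CZ)\le np^n=o(\mu)$.

{\bf Case 2.} Assume that $\lambda$, and hence $\mu$, tends to a positive limit. The range $n^{1/4}\le s\le1/(4p)$ contributes $o(1)$, because $g=o(1)$ there. Fix $w$ with $s<n^{1/4}$, and suppose that $Qw$ is constant and $\CZ$ fails. Then either every row meets the support of $w$, or $Qw=0$ and some row meets the support at least twice. This has probability at most
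$$(sp)^n+n(sp)^2\theta_s^{n-1}=O(n^{-1/2}d^2e^{-sd}).$$
Summing over $w$ and $s$ gives $O(n^{-1/2}d^2e^{2\lambda})=o(1)$.
\end{proof}

Let $\CL$ be the event that some set of at most $n^{0.9}$ rows of $Q$ is dependent modulo $3$. A \emph{quadruple event} is an event $\Br_i+\Br_j=\Br_k+\Br_l$ with four distinct indices. There are $3\binom n4$ of them.

\begin{lemma}[Relations among rows]\label{lemma:rows}
If $p\ge0.45$, then $\P(\CL\setminus\CR)=O(\beta^n)$. If $p=1/2$, then the probability that $\CL$ holds, while $\CR$ and all quadruple events fail, is $O(0.35^n)$.
\end{lemma}

\begin{proof}(of Lemma \ref{lemma:rows})
There are $e^{o(n)}$ possible relations, and passing to the iid model for the rows involved costs $e^{o(n)}$. No relation has length one, and a relation of length two forces $\CR$. Applying \eqref{eqn:three} with $s\ge3$ to each column proves the first statement.

Let $p=1/2$. The congruence $\Br_i+\Br_j+\Br_k\equiv0$ forces $\CR$. The congruence $\Br_i+\Br_j\equiv\Br_k$ would be an equality, which the row-sums forbid. The congruence $\Br_i+\Br_j\equiv\Br_k+\Br_l$ is also an equality, so it is a quadruple event. An iid column satisfies any other relation of length four with probability $5/16$, and any longer relation with probability at most $11/32$.
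\end{proof}

\section{Proof of Theorems \ref{theorem:main} and \ref{theorem:all}}\label{section:proof}

We take the results of Section \ref{section:tools} for granted here. They show that singularity without a short relation is negligible.

\begin{lemma}\label{lemma:long}
If $d\ge\frac12\log n$, then
\begin{equation}\label{eqn:weak}
\P(Q\mbox{ is singular and }\CS\mbox{ fails})=O(n/R).
\end{equation}
If $p\ge0.45$, then
\begin{equation}\label{eqn:strong}
\P(Q\mbox{ is singular and both }\CS,\CL\mbox{ fail})=O\bigg(1.35^{-n}\binom nd^{-1}\bigg).
\end{equation}
\end{lemma}

\begin{proof}(of Lemma \ref{lemma:long})
Let $\mathcal D$ be the event that $\Br_n$ lies in the span of the other rows and $\CS$ fails. On $\mathcal D$ we have $Qv=b\one$, and so $v$ is spread. By Theorem \ref{theorem:conc}, every event $\mathcal F$ determined by $Q'$ satisfies
\begin{equation}\label{eqn:product}
\P(\mathcal D\cap\mathcal F)\le O(1/R)\,\P(\mathcal F)+e^{-\omega(n)}.
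\end{equation}
Take $\mathcal F$ to be the whole space and use the symmetry of the rows. As $R\le2^n$, we get \eqref{eqn:weak}.

Now let $p\ge0.45$, so that $R\ge1.9^n$. By \eqref{eqn:weak} and Lemma \ref{lemma:columns}(i), $Q$ is singular with probability $O(0.6^n)$. In particular, this bounds the probability that $Q'$ has rank less than $n-1$. Let $\mathcal F$ be the event that $K(Q')$ has an element of finite order at least $1.39^n$. Theorem \ref{theorem:torsion} now gives $\P(\mathcal F)=O(1.36^{-n})$.

Suppose that $Q$ is singular, that $\CL$ fails, and that the conclusion of Theorem \ref{theorem:torus} holds for $Q$. By Cramer's rule there is a primitive $u\in\Z^n$ with $u^TQ=0$ and $|u|_\infty\le n^{n/2}$. It has more than $n^{0.9}$ nonzero coordinates. For a prime $n^{n/2}<\ell\le n^n$, the subgroup of $K(Q)$ generated by $u/\ell$ is therefore admissible. Its elements $tu/\ell$ with $0\le t\le\ell/(\sqrt n|u|_\infty)$ have norm at most $1$. So Theorem \ref{theorem:torus}(i) gives
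$$|u|_\infty\ge1.4^n/\sqrt n\ge1.39^n.$$

At the cost of a factor $n$, assume that $|u_n|\ge1.39^n$. The point $(u_1,\dots,u_{n-1})/u_n$ belongs to $K(Q')$, and it has order $|u_n|$ because $u$ is primitive. Thus, if $\CS$ fails too, both $\mathcal D$ and $\mathcal F$ hold. Since $1.36\cdot2^{-0.005}>1.35$, the bound \eqref{eqn:strong} follows from \eqref{eqn:product}.
\end{proof}

\begin{proof}(of Theorem \ref{theorem:main})
Let $\kappa$ be the probability of one quadruple event. In $\pm1$ notation, the four rows involved must have all their columns among
$$\pm(1,1,1,1),\qquad\pm(1,-1,1,-1),\qquad\pm(1,-1,-1,1),$$
and these columns must add up to zero. The three vectors are independent, so we are counting closed walks of length $n$ in $\Z^3$. By the local limit theorem there are $(2+O(1/n))(3/(2\pi n))^{3/2}6^n$ such walks. Dividing by $\binom n{n/2}^4$, we find
$$3\binom n4\kappa=(1+O(1/n))\frac{3\sqrt{6\pi}}{64}\,n^{9/2}\Big(\frac38\Big)^n.$$

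The right-hand side of \eqref{eqn:strong} is $O(\sqrt n\,2.7^{-n})$, and $2.7>8/3$. Together with Lemmas \ref{lemma:columns}(ii) and \ref{lemma:rows}, this gives
$$\P(Q_n\mbox{ is singular})\le E_n+3\binom n4\kappa+O(n^4(3/8)^n).$$

For the lower bound we apply the Bonferroni inequality to the $O(n^4)$ elementary and quadruple events. It suffices to show that any two of them intersect with probability at most $n^{O(1)}(3/8-2^{-8})^n$.
\begin{itemize}
\item Two column events impose two distinct affine equations over $\F_2$ on at most four entries of each row. This has probability at most $(1/4+O(1/n))^n$.
\item Given an event on at most four rows, a column event still has probability $O(2^{-n})$. Also, two equalities of rows are independent. These intersections have prob\-abil\-ity $O(n4^{-n})$.
\item A quadruple event and another row event involve at most eight rows, so we may use the iid model at polynomial cost. The $(0,1)$ solutions of $x_1+x_2=x_3+x_4$ span that hyperplane, so the second equation excludes at least one of them. Each column therefore satisfies both with probability at most $3/8-2^{-8}$.\qedhere
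\end{itemize}
\end{proof}

\begin{proof}(of Theorem \ref{theorem:all})
The events that given columns vanish are pairwise negatively correlated, so $\P(\CZ)\ge\mu/(1+\mu)$ by the second moment method. This settles the case $d-\log n\to-\infty$. Passing to subsequences, we may assume that $d-\log n$ is bounded below, so that $\mu=O(1)$ and $\nu=o(1)$.

Two equalities of rows are independent. A given zero column and a given equality of rows occur together with probability $(1-p)^{n-1}\binom nd^{-1}$. So the second moment method also gives $\P(\CZ\cup\CR)=\Theta(\mu+\nu)$, and $\P(\CZ\cup\CR)=(1+o(1))(\mu+\nu)$ when $\mu\to0$. It remains to show that singularity outside $\CZ\cup\CR$ has probability $o(\mu+\nu)$.

{\bf Case 1.} If $p<1/100$, use Lemma \ref{lemma:columns}(iii) and \eqref{eqn:weak}, noting that $ne^{-2d}=o(\mu)$.

{\bf Case 2.} Let $p\ge1/100$. We first check that $n^2\beta^n=o(\mu+\nu)$. If $d\ge n/2-\sqrt n$, then $\beta^n=O(2^{-n})$, while $\nu=\Omega(n^{5/2}2^{-n})$. Otherwise
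$$\frac\beta{1-p}=1-\frac{p(1-2p)}{1-p}\le1-\frac1{50\sqrt n},$$
and $n^2\beta^n=o(\mu)$. So $\P(\CS\setminus\CZ)=o(\mu+\nu)$.

For $p\ge0.45$ we conclude by Lemma \ref{lemma:rows} and \eqref{eqn:strong}. For $p<0.45$, \eqref{eqn:iid} and $\binom nd\le(100e)^d$ give
$$n/R\le3\sqrt d\,\mu\,(9/11)^d(100e)^{0.005d}=o(\mu),$$
and we conclude by \eqref{eqn:weak}.
\end{proof}

\section{The Concentration Step}\label{section:conc}

In this section $q$ denotes a power of $3$, and $q_0$ is the largest such power not exceeding $\sqrt d$. Define
$$f_q(w,a):=q\,\P_\Bx(w\cdot\Bx\equiv a\bmod q).$$
Clearly $f_{3q}\le3f_q$. We rely on the following count.

\begin{lemma}\label{lemma:count}
For $q_0<q\le R$, the proportion of pairs $(w,a)\in(\Z/q\Z)^{n+1}$ with $f_q-f_{q_0}\ge1$ is at most $2^nd^{-n/603}$.
\end{lemma}

\begin{proof}(of Theorem \ref{theorem:conc})
A spread vector has at least $\gamma n/2$ disjoint pairs of coordinates which differ modulo $3$, because the coordinates missed by a maximal family of such pairs are all congruent. So if $v$ is spread, Lemma \ref{lemma:LO} gives $f_{q_0}(v,b)\le L$ for a constant $L$.

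Suppose also that $\P_\Bx(v\cdot\Bx=b)>(3L+3)/R$. Then $f_q(v,b)>L+1$ for some $q_0<q\le R$. For the least such $q$, the reduction $(w,a)$ of $(v,b)$ modulo $q$ satisfies
$$f_{q_0}(w,a)+1\le f_q(w,a)\le3L+3.$$
A fixed pair with this property satisfies $Q'w=a\one$ with probability at most $((3L+3)/q)^{n-1}$. By Lemma \ref{lemma:count}, the total probability is at most
$$\sum_{q\le R}q^2(3L+3)^n2^nd^{-n/603}=e^{-\omega(n)}.\qedhere$$
\end{proof}

\begin{proof}(of Lemma \ref{lemma:count})
Let $m=2\lfloor n/\log d\rfloor$, so that $m=o(n)$ and $pm=d^{1-o(1)}$. Let $A$ consist of $m$ independent copies of $\Bx$. Let $G$ be the set of $t\in\T$ with $qt=0$ and $q_0t\ne0$, and put $K=\{y\in K(A):qy=0\}$. By Fourier inversion,
$$f_q(w,a)-f_{q_0}(w,a)=\sum_{t\in G}\E_\Bx\,e\big(t(w\cdot\Bx-a)\big).$$
Raise this to the even power $m$ and average over $(w,a)$. Orthogonality shows that the proportion in question is at most
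$$\sum_{y\in G^m}\P(y^TA=0)=\E|K\cap G^m|.$$

We first bound the size of $K$. Let $k$ count the rows of $A$ which lie, modulo $3$, in the span of the earlier rows. Then $A$ has an $m-k$ by $m-k$ minor which is a unit modulo $q$, and so $|K|\le q^k$.

Given the earlier rows, each row is counted with probability at most $\delta:=\binom nd^{-1}\sum_{i\le d}\binom mi$. If $p\ge1/100$, then $\delta\le2^m/\binom nd$. If $p<1/100$, then
$$\delta\le p^d(100p)^{-d}(1+100p)^m\le100^{-d}e^{o(d)}.$$
In both cases $R^{1.005}\delta\le1$, and therefore
\begin{equation}\label{eqn:size}
\E|K|^{1.005}\le(1+R^{1.005}\delta)^m\le2^m.
\end{equation}

Next we bound the probability that $K$ meets $G^m$, working in the iid model. Each coordinate of a fixed $y\in G^m$ has order greater than $\sqrt d$. By \eqref{eqn:char}, H\"older's inequality and \eqref{eqn:gauss}, a column is orthogonal to $y$ with probability at most
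$$\max_i\frac1q\sum_{t=0}^{q-1}e^{-4pm\|ty_i\|^2}\le d^{-1/2+o(1)}.$$
The subgroup of $(\Z/q\Z)^m$ generated by the columns is a $3$-group of rank at most $m$. By Nakayama's lemma it is generated by some $m$ of the columns, and these determine $K$. Choose their positions, expose them, and select a $y\in G^m$ with $qy=0$ that is orthogonal to them. All the other columns must then be orthogonal to $y$. Returning to our model by \eqref{eqn:iid}, we get
$$\P(K\cap G^m\ne\emptyset)\le(3\sqrt d)^m2^nd^{-(1/2-o(1))(n-m)}\le d^{-n/3}.$$
Combine this with \eqref{eqn:size} by H\"older's inequality, with exponents $1.005$ and $201$.
\end{proof}

\section{Subgroups of the kernel}\label{section:torus}

We now prove Theorem \ref{theorem:torus}. Let $\Bc_1,\dots,\Bc_n$ be the columns of $A$, and let $T$ range over the integers in $[1,1.4^n]$. Put
$$\psi(\theta)=(0.505+0.495\cos2\pi\theta)^{1/2},\qquad\psi(\xi)=\prod_i\psi(\xi_i)\quad\mbox{for }\xi\in\T^N.$$
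Since $p\ge0.45$, we have $|1-p+pe(\theta)|\le\psi(\theta)$. Moreover, $\log\psi$ is Lipschitz on $\T$, and $e^{-C\|\theta\|^2}\le\psi(\theta)\le e^{-1.98\|\theta\|^2}$ for a constant $C$. With $\tau=e^{-\log^2n}$, define
$$\Psi_T(y)=\max_{\zeta\in\T^N}\sum_{|t|<T}\min\big(\psi(ty+\zeta),\tau\big).$$
Call $y\in\T^N$ \emph{$T$-regular} if $\Psi_T(y)\le3/n$ and at most $\log^2n$ integers $|t|<2T$ satisfy $\|ty\|\le2\log n$. Let $V_T$ be the random set of $T$-regular $y$ with $\|y\cdot\Bc_j\|\le1/(2T)$ for all $j$.

\begin{claim}\label{claim:smallball}
For every fixed $y$, we have $\P(y\in V_T)\le T^{1-n}(\log n)^{4n}$.
\end{claim}

\begin{proof}(of Claim \ref{claim:smallball})
We may assume that $y$ is $T$-regular. Detecting the row-sum by a Fourier integral and using \eqref{eqn:iid}, we have for $\theta\in\T^n$
$$|\E\,e(\theta\cdot\Bx)|\le3\sqrt d\int_\T\prod_{j=1}^n\psi(\theta_j+z)\,dz.$$
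The Fej\'er kernel $|T^{-1}\sum_{0\le t<T}e(t\theta)|^2$ is at least $4/\pi^2$ when $\|\theta\|\le1/(2T)$. Its Fourier coefficients lie in $[0,1/T]$ and vanish for $|t|\ge T$. Apply it to each $y\cdot\Bc_j$, expand, and use the independence of the rows. This gives
$$\P(y\in V_T)\le\Big(\frac{\pi^2}{4T}\Big)^n(3\sqrt d)^N\int_{\T^N}\Big(\sum_{|t|<T}\psi(ty+\zeta)\Big)^nd\zeta.$$
Terms with $\|ty+\zeta\|\ge\log n$ are at most $\tau$. If all the terms are of this kind, the sum is at most $3/n$. The other $\zeta$ lie in $2T$ balls of radius $\log n$, each of volume $(O(\log n)/\sqrt n)^N$. For such $\zeta$, taking differences shows that at most $\log^2n$ values of $t$ have $\|ty+\zeta\|<\log n$, so the sum is at most $2\log^2n$. Adding the two contributions proves the claim.
\end{proof}

We introduce three kinds of deterministic subsets of $\T^N$.
\begin{itemize}
\item $W_1(T)$ consists of the $y$ with $\Psi_T(y)\ge1/(2n)$.
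\item $W_2$ consists of the $y$ such that $\|ty\|\le n^{0.41}$ for at least $n^{0.8}/2$ integers $0\le t<2^n$.
\item For a face $F$ of dimension at least $0.49n$, $W_3(T,F)$ consists of the $y$ such that $\|y\cdot z\|\le1/T$ for a proportion at least $e^{\sqrt n}/T$ of the points $z\in F$.
\end{itemize}

\begin{claim}\label{claim:volume}
The sets $W_1(T)$ and $W_3(T,F)$ have volume at most $n^{-3n}$, and $W_2$ has volume at most $n^{-0.7n}$.
\end{claim}

\begin{proof}(of Claim \ref{claim:volume})
Let $k=\lfloor\frac12\log^2n\rfloor$. Call $(t_1,\dots,t_k)$ \emph{dissociated} if no nontrivial combination of its entries with coefficients in $\{0,\pm1\}$ vanishes. For such a tuple and any $z$, expanding the product gives $\int_\T\prod_j\psi(t_j\theta+z)^2d\theta=0.505^k$. By the Cauchy-Schwarz inequality,
$$\int_{\T^N}\prod_{j=1}^k\psi(t_jy+\zeta)\,dy\le0.505^{kN/2}\quad\mbox{for every }\zeta.$$
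If $y\in W_1(T)$, then the sum defining $\Psi_T(y)$ is at least $1/(3n)$ at some $\zeta$ in the grid $n^{-2}\Z^N$. When a dissociated tuple is built one entry at a time, at most $3^k$ values are forbidden at each step, and $3^k\tau\le1/(12n)$. So the products $\prod_j\psi(t_jy+\zeta)$, over dissociated tuples with $|t_j|<T$, have sum at least $(4n)^{-k}$. As $1.4^2\cdot0.505<1$, Markov's inequality gives
$$\vol W_1(T)\le n^{2N}\big(8nT\cdot0.505^{N/2}\big)^k=\exp(-\Omega(n\log^2n)).$$

Next let $y\in W_2$, and let $S$ be its set of integers $t$. Put $h=\lceil n^{0.02}\rceil$ and $g=\psi^{2h}$. The Fourier coefficients of $g$ on $\T$ are nonnegative with sum $1$, and $\int g\le h^{-1/2}$. Hence the function $G(\theta)=|S|^{-1}\sum_{t\in S}g(t\theta)$ satisfies $\|G-\int g\|_{L^2}\le|S|^{-1/2}$. Since $0\le G\le1$, Chebyshev's inequality yields
$$\int_\T G^{100}\le h/|S|+(2h^{-1/2})^{100}\le n^{-0.77}.$$
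So there are $t_1,\dots,t_{100}\in S$ with $\int_\T\prod_jg(t_j\theta)\,d\theta\le n^{-0.77}$. On the other hand,
$$\prod_j\psi(t_jy)^{2h}\ge\exp(-O(hn^{0.82}))\ge e^{-n}.$$
Apply Markov's inequality for each tuple that satisfies the integral bound. We obtain $\vol W_2\le2^{100n}e^nn^{-0.77N}\le n^{-0.7n}$.

Finally, let $z_1,\dots,z_m$ be independent uniform points of $F$, where $m=\lfloor n^{2/3}\rfloor$. If they have rank $r$, then the set of $y$ with $\|y\cdot z_i\|\le1/T$ for all $i$ has volume at most $(2/T)^r$. By Odlyzko's bound and $2^{0.49}>1.4$, each $z_i$ lies in the span of its predecessors with conditional probability at most $2^{m-0.49n}\le1/T$. Thus
$$\int_{\T^N}\P_{z\in F}(\|y\cdot z\|\le1/T)^m\,dy\le\E(2/T)^r\le(3/T)^m.$$
Therefore $\vol W_3(T,F)\le(3e^{-\sqrt n})^m\le n^{-3n}$.
\end{proof}

\begin{proof}(of Theorem \ref{theorem:torus})
There are $e^{O(n)}$ choices of $T$ and of a set $W$ from the list above. By Claim \ref{claim:smallball} and Markov's inequality, with probability $1-e^{-\omega(n)}$ all of them satisfy
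\begin{equation}\label{eqn:volume}
\vol(V_T\cap W)\le n^{n/10}\,T^{-N}\vol W.
\end{equation}
We assume this, and the rest of the proof is deterministic. A \emph{small cube of scale $T$} is an $\ell^\infty$ ball of radius $1/(Tn^2)$. By \eqref{eqn:volume} and Claim \ref{claim:volume}, no such cube is contained in $V_T\cap W_1(T)$ or in $V_T\cap W_3(T,F)$.

Let $\Gamma\subset K(A)$ be admissible of order $q$. Put
$$U=\{\xi\in\Gamma:\|\xi\|\le3\log n\},\qquad\rho=|U|/q,\qquad T=\lfloor\min(1/\rho,1.4^n)\rfloor.$$

{\bf Step 1: a good generator.} Let $y$ be a uniform generator of $\Gamma$, and let $\varphi$ be Euler's function. For $q'\mid q$, at most $2Tq'/q$ integers $1\le t<2T$ have order $q'$ modulo $q$. For each of them, $ty$ is uniform among the $\varphi(q')$ elements of order $q'$. So the expected number of $1\le t<2T$ with $ty\in U$ is at most $2T\rho\,q/\varphi(q)=O(\log n)$. Here we used $q/\varphi(q)=O(\log\log(q+2))$ and $q\le n^n$. We may thus fix a generator $y$ with
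\begin{equation}\label{eqn:generator}
\#\{|t|<2T:ty\in U\}\le\log^2n.
\end{equation}

{\bf Step 2: a regular neighbourhood.} For $1\le T'\le T$, let
$$C_{T'}=\Big\{y+z:\ z\in\R^N,\ |z|_2\le\frac1{4T'},\ |z\cdot\Bc_j|\le\frac1{4T'}\mbox{ for all }j\Big\}.$$
Let $y''$ lie in a small cube of scale $T'$ centred in $C_{T'}$. Then $\|y''\cdot\Bc_j\|\le1/(2T')$ for all $j$, and $\|ty''-ty\|\le1$ for $|t|<2T'$. By \eqref{eqn:generator}, $y''$ belongs to $V_{T'}$ as soon as $\Psi_{T'}(y'')\le3/n$.

We show by induction on $T'$ that $\Psi_{T'}\le1/n$ on $C_{T'}$. This is clear for $T'=1$. If it holds for $T'-1$, then $\Psi_{T'}\le1/n+2\tau$ on $C_{T'}\subset C_{T'-1}$. Suppose that $\Psi_{T'}(y')>1/n$ at some $y'\in C_{T'}$. On the small cube of scale $T'$ around $y'$, the function $\Psi_{T'}$ varies by a factor $1+O(1/n)$. This cube is then contained in $V_{T'}\cap W_1(T')$, which is impossible.

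It follows that $C_T\subset V_T$. By Hoeffding's inequality, at least half of the $z$ with $|z|_\infty\le1/(T\sqrt n\log n)$ give points of $C_T$. Hence
\begin{equation}\label{eqn:cell}
\vol C_T\ge(T\sqrt n\log n)^{-N}.
\end{equation}

{\bf Step 3: proof of (i).} Assume that $\rho>1/q_*$. Then $U\ne\{0\}$ and $T\ge1/(2\rho)$. Let $H$ be the subgroup generated by $U$. More than $n^{0.9}$ coordinates are not identically zero on $H$. For each of them, the mean over $H$ of $\|\xi_i\|^2\ge(1-\cos2\pi\xi_i)/(2\pi^2)$ is at least $1/20$. So $H$ has an element of norm at least $n^{0.45}/5$.

The word length of this element with respect to $U$ exceeds $3k$, where $k=\lceil n^{0.4}\rceil$. We may therefore choose elements of word lengths $0,3,\dots,3(k-1)$. The translates of $U$ by these elements are disjoint. Consequently the set $U'=\{\xi\in\Gamma:\|\xi\|\le9k\log n\}$ has density at least $k\rho$ in $\Gamma$.

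By averaging, some $\xi\in\Gamma$ satisfies $\xi+ty\in U'$ for at least $k^2T\rho\ge n^{0.8}/2$ integers $0\le t<kT$. Subtracting the least of them, we find as many integers $0\le t<kT$ with $\|ty\|\le18k\log n$. For these $t$ and all $y'\in C_T$, we have $\|ty'\|\le18k\log n+k\le n^{0.41}$. Thus $C_T\subset V_T\cap W_2$. Now \eqref{eqn:volume} gives $\vol C_T\le n^{-0.6n}T^{-N}$, which contradicts \eqref{eqn:cell}.

{\bf Step 4: proof of (ii).} By (i), $T\ge q_*/2$. Suppose that a proportion at least $e^{\sqrt n}/T$ of a face $F$ as in (ii) is orthogonal to $y$. Then the small cube of scale $T$ around $y$ lies in $W_3(T,F)$. It also lies in $C_T\subset V_T$, which is impossible.
\end{proof}

\section{The Torsion Step}\label{section:torsion}

Throughout this section $p\ge0.45$, and $\Bc_1,\dots,\Bc_n$ are the columns of $Q'$. Every event considered is understood to include the condition that $Q'$ has rank $n-1$. Then $K(Q')$ is finite, and the vectors $w$ with $Q'w$ constant form the span of $v$ and $\one$.

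\begin{lemma}\label{lemma:classes}
Outside an event of probability $O(0.6^n)$, the following holds. For every prime power $q\ge\log n$, no residue class modulo $q$ contains more than $n/100$ coordinates of $v$.
\end{lemma}

\begin{proof}(of Lemma \ref{lemma:classes})
Suppose that $v$ is constant modulo $q=\ell^i$ outside a set $J$ of size $g\le n-2$. If $v$ is constant outside $J$ even as an integer vector, we take $q$ to be a fixed prime in $[\log n,n]$. Let $M$ be the matrix with columns $\Bc_j$, $j\in J$, and $\one$. Subtracting a constant from $v$, we obtain a solution of
\begin{equation}\label{eqn:system}
Q'w\equiv a\one\pmod q,\qquad w\mbox{ is supported on }J,\qquad w\not\equiv0\pmod\ell.
\end{equation}

By Nakayama's lemma, some set $I$ of $g+1$ rows of $M$ generates the same module over the local ring $\Z_{(\ell)}$ as all the rows. So the congruences in \eqref{eqn:system} indexed by $I$ imply the others. Also $q$ divides $\det M_I$. If this determinant is zero, then the columns of $M$ are dependent, so $v$ is constant outside $J$ and $q$ is the fixed prime. Otherwise $q$ is one of the $O(n\log n)$ prime powers dividing a nonzero integer of size at most $n^n$.

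We may therefore choose $J$ and $I$, expose the rows in $I$, and choose $q$ from $O(n\log n)$ candidates. We then select a solution $(w,a)$ of the exposed congruences, with any further property that the true solution is known to have. Each of the remaining $n-g-2$ rows must satisfy $w\cdot\Bx\equiv a$. We use this twice.

First take $g=\lfloor\sqrt n\rfloor$ and $q$ prime. Pick $j$ with $w_j\not\equiv0$, and condition on the other coordinates of $\Bx$ in $J$. This shows that $\P(w\cdot\Bx\equiv a)\le1-p+o(1)\le0.56$. There are $e^{o(n)}$ choices in all. So, outside an event of probability $O(0.6^n)$, there is no prime modulo which $v$ is constant outside a set of size $\lfloor\sqrt n\rfloor$.

Next take $g=\lfloor0.99n\rfloor$ and $q\ge\log n$. By the first application, we may require $w$ to have at least $\sqrt n/2$ disjoint pairs of coordinates whose differences are units. Then $\P(w\cdot\Bx\equiv a)=o(1)$ by Lemma \ref{lemma:LO}. There are $e^{O(n)}$ choices, so the total probability is $e^{-\omega(n)}$.
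\end{proof}

\begin{proof}(of Theorem \ref{theorem:torsion})
We assume the conclusions of Lemma \ref{lemma:classes} and of Theorem \ref{theorem:torus} for $Q'$, and we discard two more events of probability $O(0.6^n)$.

The first is that $K(Q')$ has a nonzero element with at most $n^{0.9}$ nonzero coordinates. Some multiple of such an element has prime order $\ell$, so a set of at most $n^{0.9}$ rows is dependent modulo $\ell$. These rows are independent over the rationals, so $\ell$ divides a nonzero minor and $\ell=e^{o(n)}$. By Odlyzko's bound, the event has probability at most $e^{o(n)}/\binom nd$.

Call two columns \emph{close} if they differ in fewer than $0.49n$ places. The second event is that there are $\sqrt n$ disjoint close pairs. Since $2p(1-p)\ge0.495$, Chernoff's bound and \eqref{eqn:iid} show that it has probability $\exp(-\Omega(n^{3/2}))$. Outside it, only $O(n^{3/2})$ pairs are close.

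Now suppose that $K(Q')$ has an element of order $D\ge1.39^n$. For uniform independent indices $j,k$, Lemma \ref{lemma:classes} gives
$$\E\log\gcd(D,v_j-v_k)=\sum_{\ell^i\mid D}\log\ell\cdot\P(\ell^i\mid v_j-v_k)\le\frac{\log D}{100}+\log^2n.$$
By Markov's inequality, at least half of the pairs have $\gcd(D,v_j-v_k)\le D^{0.02}e^{2\log^2n}$. Choose such a pair for which $\Bc_j,\Bc_k$ are not close, and put $\Delta=d(v_j-v_k)$. Then $\Delta\ne0$ and
$$D/\gcd(D,\Delta)\ge Y:=1.37^n.$$

Let $B$ be the square matrix obtained from $Q'$ by replacing the two columns $\Bc_j,\Bc_k$ with their sum. The columns of $B$ add up to $d\one$. Together with $Q'v=b\one$, this shows that $\Delta\Bc_j$ is an integer combination of the columns of $B$. Hence $B$ is non-singular, and
$$\Delta K(B)\subset K(Q')\subset K(B),\qquad|K(B)|=|\det B|\le n^n.$$
Choose, as a function of $B$, a cyclic subgroup $\Gamma_B\subset K(B)$ of maximal order $D_B$. As $D$ divides $D_B$, the subgroup $\Delta\Gamma_B$ of $K(Q')$ has order at least $Y$. Let $\Gamma$ be a minimal subgroup of it of order at least $Y$. Then $\Gamma$ is admissible, and $|\Gamma|$ is the product of a prime factor of $D_B$ and a divisor of $D_B$ smaller than $Y$.

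We now take a union bound. Fix $j,k$, and condition on $B$. The column $\Bc_j$ is then uniform on a face $F$ determined by $B$, whose free coordinates are those where $\Bc_j+\Bc_k$ equals $1$. We need only consider $B$ for which $F$ has dimension at least $0.49n$ and $\det B\ne0$. The number $D_B$ has $O(n\log n)$ prime factors, and its divisors below $Y$ number at most
$$Y^{0.01}\prod_{\ell\mid D_B}(1-\ell^{-0.01})^{-1}\le Y^{0.01}\exp\big(O((n\log n)^{0.99})\big).$$
A subgroup of $\Gamma_B$ is determined by its order. So $\Gamma$ belongs to a list of $Y^{0.01}e^{o(n)}$ groups determined by $B$.

By Theorem \ref{theorem:torus}(ii), we may delete from this list every group that is orthogonal to more than a proportion $2e^{\sqrt n}/Y$ of $F$. This deletion also depends only on $B$. Each remaining group is orthogonal to $\Bc_j$, as $\Gamma$ must be, with conditional probability at most $2e^{\sqrt n}/Y$. Summing over the list and over $j,k$, we obtain
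$$Y^{-0.99}e^{o(n)}=O(1.36^{-n}).\qedhere$$
\end{proof}

\end{document}
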